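\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Span}{\operatorname{span}}

\title[Free boundary minimal hypersurfaces in convex bodies]{Sheeting and existence of free boundary minimal hypersurfaces in arbitrary convex bodies}
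\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex body in $\R^{n+1}$, $3\le n+1\le 7$, contains infinitely many embedded free boundary minimal hypersurfaces. Nothing is assumed about the regularity of the boundary or the size of its angles. The analytic basis is a sheeting theorem for stable free boundary minimal hypersurfaces that requires no control on the curvature of the boundary. From it we deduce that, as smooth convex bodies degenerate, free boundary minimal hypersurfaces of bounded area and index converge with multiplicity one to a connected limit, unless the limit consists of parallel flat cross-sections.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^{n+1}$ be a convex body, that is, a compact convex set with non-empty interior $K^\circ$. A classical problem asks for hypersurfaces in $K$ that are critical for area when their boundary may slide along $\bd K$. For smooth strictly convex $K\subset\R^3$, Struwe \cite{St} found a solution of disk type, and Gr\"uter and Jost \cite{GJ} found an embedded one. Disks in tetrahedra and in other polyhedra were studied by Smyth \cite{Sm} and Jost \cite{Jo}.

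When the boundary is smooth, min-max theory now gives much more. Li and Zhou \cite{LZ} developed the free boundary Almgren--Pitts theory and, following Marques and Neves \cite{MN}, obtained infinitely many solutions in smooth strictly convex bodies of dimension $3\le n+1\le7$. Index bounds and generic multiplicity one were proved in \cite{GLWZ} and \cite{SWZ}, and Z.~Wang \cite{Wa} proved the free boundary version of Yau's conjecture in general. These results rest on estimates for stable hypersurfaces \cite{GLZ}. Bellettini, Li, Parise and Sarnataro \cite{BLPS} recently established the Schoen--Simon theory \cite{SS} at a smooth boundary in all dimensions. The constants in all of these estimates depend on the curvature of the boundary.

Less is known for singular boundaries. Edelen and Li \cite{EL} proved an Allard-type theorem and partial regularity of minimizers in locally polyhedral domains, and Leonardi and Vianello \cite{LV} studied almost-minimizers in convex sets. Mazurowski and T.~Wang \cite{MW1} proved curvature estimates for stable hypersurfaces in locally wedge-shaped manifolds of dimension at most six, when the wedge angles are acute, or right with a compatibility condition. They used these in \cite{MW2} to construct one min-max hypersurface. There they ask whether generically there are infinitely many, and whether min-max theory can be carried out in polyhedra. The restriction on the angle is natural for a pointwise estimate. In a wedge of angle $\theta$, Neumann harmonic functions can behave like $r^{\pi/\theta}$, so bounded curvature is not expected once $\theta>\pi/2$.

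In this paper we treat all convex bodies. In place of a curvature bound we prove directly one of its main consequences, that distinct sheets of a stable hypersurface are not joined to each other.

We first explain the terminology; precise definitions are in Section \ref{sec:prelim}. A connected, smooth, properly embedded minimal hypersurface $\Sigma\subset K^\circ$ of finite area is \emph{stationary with free boundary} if its co-normal, defined through the divergence theorem, is an outer normal of $K$. It is a \emph{free boundary minimal hypersurface} (FBMH) if the co-normal is almost everywhere an \emph{extreme} outer normal. Where $\bd K$ is differentiable, both conditions express orthogonality. Where $\bd\Sigma$ runs along an edge, the second asks that $\Sigma$ be orthogonal to one of the two faces, which is the condition introduced in \cite{MW1}. For example, a plane of symmetry of the regular tetrahedron is stationary but is not an FBMH. Finally, a \emph{flat cross-section} of $K$ is a hyperplane section $P$ with unit normal $e$ such that $K\subset P+\R e$. It may be a facet of $K$.

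Our first result is the sheeting theorem. Convex bodies always converge in the Hausdorff distance.

\begin{theorem}\label{thm:sheet}
Let $3\le n+1\le7$, let $K_j$ be smooth convex bodies converging to a convex body $K$, and let $W\subset\R^{n+1}$ be an open ball. Let $\Sigma_j$ be stable, smooth, properly embedded free boundary minimal hypersurfaces in $K_j\cap W$ with bounded area, converging as varifolds. Let $S$ be a component of the limit in $K^\circ\cap W$, of multiplicity $m$, and let $W'\Subset W$ be open. Then $\Sigma_j\cap W'$ contains $m$ disjoint subsets, each of which is a union of connected components and converges to $S$ with multiplicity one in $W'$.
\end{theorem}

The point is that $W'$ may meet $\bd K$. However $\bd K_j$ degenerates, no neck or fold near it can join two sheets. The second result is a global compactness theorem.

\begin{theorem}\label{thm:compact}
Let $3\le n+1\le 7$, and let $K_j$ be smooth convex bodies with positive principal curvatures converging to a convex body $K$. Let $\Sigma_j\subset K_j$ be compact, smooth, properly embedded free boundary minimal hypersurfaces with bounded area and Morse index. Then a subsequence converges as varifolds in $\R^{n+1}$ to one of the following:
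\begin{itemize}
\item[(i)] a connected hypersurface $\Sigma\subset K^\circ$ of multiplicity one that is stationary with free boundary, the convergence being smooth in $K^\circ$;
\item[(ii)] a finite sum of parallel flat cross-sections with integer multiplicities.
\end{itemize}
If the $K_j$ are the Gaussian smoothings \eqref{eq:gauss} of $K$, then $\Sigma$ in {\rm(i)} is an FBMH.
\end{theorem}

The main application is the free boundary version of Yau's conjecture for all convex bodies. Let $\omega_p(K)$ denote the $p$-width of $K$.

\begin{theorem}\label{thm:main}
Every convex body $K\subset\R^{n+1}$, $3\le n+1\le7$, contains infinitely many FBMHs. Moreover, each $\omega_p(K)$ is either the area of an FBMH or an integer multiple of the area of a flat cross-section.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} covers convex polytopes and convex locally wedge-shaped domains with arbitrary angles. It therefore answers the two questions from \cite{MW2} for convex Euclidean domains, with no genericity assumption. In $\R^3$, the surfaces in Theorem \ref{thm:compact}(i) are conformal images of compact bordered Riemann surfaces, continuous up to the boundary (Proposition \ref{prop:param}). We do not prove that the closure of an FBMH is an embedded manifold with boundary at the non-smooth points of $\bd K$.
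\end{remark}

The proofs of sheeting theorems in \cite{SS,Be,BLPS} estimate the tilt of the hypersurface against a reference vector field. At a free boundary this field must be tangent to $\bd K_j$, and its derivatives bring in the curvature of $\bd K_j$. We use no reference field. Our starting point is that $\bd\Sigma_j$ is convex in $\Sigma_j$. Combining the Bochner formula with stability, as in Schoen--Yau \cite{SY} and Cao--Shen--Zhu \cite{CSZ}, we get uniform $W^{2,2}$ estimates for the Dirichlet and Neumann problems on $\Sigma_j$. A commutator identity, of the kind used by Ambrosio and Trevisan \cite{AT}, then shows that the capacity between two sheets tends to zero. Finally, an iteration shows that a small capacity must vanish. Running a De Giorgi iteration on a stable hypersurface is an idea of Bellettini \cite{Be}, and the conclusion is related to the connectedness theorem of Bombieri and Giusti \cite{BG} for minimizers. Theorem \ref{thm:main} combines Theorem \ref{thm:compact} with the counting argument of \cite{MN} and a perturbation of the metric in the spirit of Irie--Marques--Neves \cite{IMN}.

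\subsection{Organization}
Section \ref{sec:prelim} contains definitions and basic inequalities. Theorem \ref{thm:sheet} is proved in Section \ref{sec:sheet}. Section \ref{sec:bdry} identifies the boundary condition satisfied by limits. Theorems \ref{thm:compact} and \ref{thm:main} are proved in Sections \ref{sec:compact} and \ref{sec:minmax}. Two area estimates, which replace the monotonicity formula, are proved in Appendix \ref{app}.

\section{Preliminary}\label{sec:prelim}

Throughout, $2\le n\le6$ and $K_j\to K$, with $K_j$ smooth. Constants $c,C>0$ may depend on $K$, on area and index bounds, and on fixed sets and test functions. They never depend on $j$.

\subsection{Convex bodies}
Let $N_K(x)$ be the cone of outer normals at $x\in\bd K$. A normal is \emph{extreme} if it spans an extreme ray of $N_K(x)$. Limits of outer normals of $K_j$ are outer normals of $K$. We place the origin in $K^\circ$, so that for some $r_0>0$,
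\begin{equation}\label{eq:star}
x\cdot\eta\ge r_0\quad\text{for each unit outer normal $\eta$ of $K$ or $K_j$ at $x$.}
\end{equation}
A \emph{facet} is an $n$-dimensional face. The \emph{edge set} is $\bd^EK=\{x\in\bd K:\dim N_K(x)\ge2\}$. By Alberti \cite{Al}, it is covered by countably many $C^2$ submanifolds of dimension $n-1$ and an $\mH^{n-1}$-null set.

Let $\gamma$ be the Minkowski gauge of $K$, and let $\gamma_s$ be its convolution with the Gaussian of variance $s^2$. The \emph{Gaussian smoothings} of $K$ are the bodies
\begin{equation}\label{eq:gauss}
K_j=\{\gamma_{s_j}\le1\},\qquad s_j\to0.
\end{equation}
They converge to $K$, and they have positive principal curvatures because $D^2\gamma_s>0$.

\subsection{Free boundary minimal hypersurfaces}
Let $W\subset\R^{n+1}$ be open. A \emph{classical FBMH} in $K_j\cap W$ is a smooth two-sided minimal hypersurface $\Sigma$, properly embedded in $K_j\cap W$, such that $\bd\Sigma=\Sigma\cap\bd K_j$ and the outer co-normal $\eta$ is the outer normal of $K_j$. It need not be connected. We write $\nu$ for its unit normal, $A$ for its second fundamental form, and $\II\ge0$ for that of $\bd K_j$. Stability and index refer to the form
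\[
Q(f)=\int_\Sigma\big(|\nabla f|^2-|A|^2f^2\big)-\int_{\bd\Sigma}\II(\nu,\nu)f^2 .
\]
In $K$ itself we use the following definition, modeled on Mantegazza's curvature varifolds with boundary \cite{Ma}.

\begin{definition}\label{def:fbmh}
Let $\Sigma\subset K^\circ$ be a connected, smooth, properly embedded minimal hypersurface with $\int_\Sigma(1+|A|)<\infty$. It is \emph{stationary with free boundary} if there is a finite measure $\sigma$ on
$\{(x,\nu,\eta)\in\bd K\times\mS^n\times\mS^n:\eta\in N_K(x),\ \eta\perp\nu\}$
such that
\begin{equation}\label{eq:weak}
\int_\Sigma\nabla\big[G(x,\nu(x))\big]\,d\mH^n=\int G(x,\nu)\,\eta\,d\sigma\qquad\text{for all }G\in C^1(\R^{n+1}\times\mS^n).
\end{equation}
It is an \emph{FBMH} if $\sigma$ can be chosen so that $\eta$ is an extreme normal at $x$ for $\sigma$-a.e.\ $(x,\nu,\eta)$.
\end{definition}

In particular $\int_\Sigma\Div_\Sigma X=\int X\cdot\eta\,d\sigma$ for every $C^1$ vector field $X$.

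\begin{definition}
A sequence $(\Sigma_j)$ is \emph{locally stable in $W$} if the following hold.
\begin{itemize}
\item[(a)] For each $W'\Subset W$ and large $j$, $\Sigma_j\cap W'$ is a classical FBMH in $K_j\cap W'$, with area bounded independently of $j$.
\item[(b)] Each point of $W$ has a neighborhood in which $\Sigma_j$ is stable for all large $j$.
\end{itemize}
A \emph{piece} of $(\Sigma_j)$ is a sequence $\Sigma_j'\subset\Sigma_j$ such that, for each $W'\Subset W$ and large $j$, $\Sigma_j'\cap W'$ is a union of components of $\Sigma_j\cap W'$.
\end{definition}

A piece is again locally stable. A partition of unity of the form $\sum\zeta_i^2=1$ shows that, for $f$ supported in $W'\Subset W$ and large $j$,
\begin{equation}\label{eq:stab}
\int_{\Sigma_j}|A|^2f^2+\int_{\bd\Sigma_j}\II(\nu,\nu)f^2\le\int_{\Sigma_j}|\nabla f|^2+C\int_{\Sigma_j}f^2 .
\end{equation}
In particular $\int|A|^2$ is locally bounded.

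\subsection{Trace and Sobolev inequalities}
Let $f\ge0$ have compact support on a classical FBMH $\Sigma$; it need not vanish on $\bd\Sigma$. The divergence theorem for $fx$ and \eqref{eq:star} give (compare \cite{EL})
\begin{equation}\label{eq:trace}
\int_{\bd\Sigma}f\le C\int_\Sigma(|\nabla f|+f).
\end{equation}
Put $\kappa=n/(n-1)$. With the Michael--Simon inequality \cite{MS}, applied to $f$ and to $f^2$, we obtain
\begin{equation}\label{eq:sob}
\|f\|_{L^\kappa}\le C\int_\Sigma(|\nabla f|+f),\qquad \|f\|^2_{L^{2\kappa}}\le C\int_\Sigma(|\nabla f|^2+f^2).
\end{equation}
As usual, the first inequality implies that relatively compact intrinsic balls satisfy
\begin{equation}\label{eq:lower}
\Area D(p,r)\ge cr^n\qquad(p\in\Sigma,\ r\le1).
\end{equation}
By \eqref{eq:trace}, a locally stable sequence has locally bounded first variation. Its varifold limits are therefore integral, by Allard's compactness theorem.

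\section{Sheeting theorem for stable free boundary minimal hypersurfaces}\label{sec:sheet}

In this section $(\Sigma_j)$ is locally stable in $W$. We fix open sets $W'\Subset W_0\Subset W$ and write $\Sigma=\Sigma_j\cap W_0$, with $j$ large. The area of $E\subset\Sigma$ is denoted by $|E|$.

\subsection{Estimates up to the boundary}

\begin{lemma}\label{lem:hess}
Let $v\in W^{2,2}_{\rm loc}(\Sigma)$ satisfy either $v=0$ or $\bd_\eta v=0$ on $\bd\Sigma$. For each Lipschitz function $\zeta$ with compact support in $W_0$,
\[
\int_\Sigma\zeta^2|\nabla^2v|^2\le C\int_\Sigma\zeta^2(\Delta v)^2+(|\nabla\zeta|^2+\zeta^2)|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $v$ is smooth. The Bochner and Gauss formulas give
\[
\Div(\nabla_{\nabla v}\nabla v-\Delta v\,\nabla v)=|\nabla^2v|^2-(\Delta v)^2-|A(\nabla v)|^2 .
\]
The $\eta$-component of this vector field is $-\II(\nabla v,\nabla v)$ in the Neumann case and $-|\nabla v|^2\operatorname{tr}_{T\bd\Sigma}\II$ in the Dirichlet case. Both are non-positive. Since $A$ is trace-free, $|A(\nabla v)|^2\le\frac{n-1}{n}|A|^2|\nabla v|^2$. Hence
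\[
\int\zeta^2|\nabla^2v|^2\le\int\zeta^2(\Delta v)^2+\frac{n-1}{n}\int|A|^2\zeta^2|\nabla v|^2+C\int|\zeta||\nabla\zeta||\nabla v||\nabla^2v| .
\]
Apply \eqref{eq:stab} to $f=\zeta|\nabla v|$. As $\frac{n-1}{n}<1$, the Hessian terms on the right can be absorbed.
\end{proof}

The next lemma gives a function that vanishes on $\bd\Sigma$ and is close to $1$ in measure. Its gradient is large, but has a small product with any controlled vector field tangent to $\bd\Sigma$.

\begin{lemma}\label{lem:cutoff}
Let $Z\subset W_0$ be compact and $0<\tau<1$. There is a smooth $\psi:\Sigma\to[0,1]$, vanishing on $\bd\Sigma$, such that
\[
\int_\Sigma|\nabla\psi|^2\le C\tau^{-2},\qquad\int_{\Sigma\cap Z}(1-\psi)\le C\tau^{1/2},\qquad\int_\Sigma|X\cdot\nabla\psi|\le C\tau^{1/8}\|\nabla X\|_{L^2}
\]
for every $C^1$ vector field $X$ on $\Sigma$ that is supported in $Z$ and tangent to $\bd\Sigma$. The constant does not depend on $\tau$.
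\end{lemma}

\begin{proof}
For smooth $g$ with $|g|\le1$, let $v_g$ minimize $\int_\Sigma\tau^2|\nabla v|^2+(v-g)^2$ among functions vanishing on $\bd\Sigma$. Then $v=v_g$ is smooth, and
\[
v-\tau^2\Delta v=g,\qquad |v|\le1,\qquad\int|\nabla v|^2\le C\tau^{-2}.
\]
Lemma \ref{lem:hess} gives $\int|\nabla^2v|^2\le C\tau^{-4}$ on compact subsets of $W_0$. For a cutoff function $\zeta$, the identity $\int\zeta^4|\nabla v|^4=-\int v\Div(\zeta^4|\nabla v|^2\nabla v)$ and Young's inequality give
\begin{equation}\label{eq:GN}
\int\zeta^4|\nabla v|^4\le C\int\zeta^4|\nabla^2v|^2+|\nabla\zeta|^4 .
\end{equation}
Thus $\|\nabla v\|_{L^4(Z)}\le C\tau^{-1}$.

Let $\psi=v_1$ and $w=1-\psi$, so that $0\le w\le1$ and $\tau^2\Delta w=w$. By \eqref{eq:trace} and the bounds above, $\int_{\bd\Sigma}\zeta^2|\nabla w|^2\le C\tau^{-3}$ and $\int_{\bd\Sigma}\zeta^2\le C$. Therefore
\[
\int_\Sigma\zeta^2w=\tau^2\int_{\bd\Sigma}\zeta^2\bd_\eta w-\tau^2\int_\Sigma\nabla\zeta^2\cdot\nabla w\le C\tau^{1/2}.
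\]
This is the second estimate. It implies $\int(\Delta\psi)^2\le C\tau^{-7/2}$ on compact sets. Lemma \ref{lem:hess} and \eqref{eq:GN} now give $\|\nabla w\|_{L^4(Z)}\le C\tau^{-7/8}$.

The derivatives $Xw$ and $Xv$ vanish on $\bd\Sigma$. Test the equation for $v$ with $Xw$, test the equation for $w$ with $Xv$, and add. This gives
\begin{align*}
\int g\,Xw&=\int X(vw)+\tau^2\big(\nabla(Xw)\cdot\nabla v+\nabla(Xv)\cdot\nabla w\big)\\
&=\int X\big(vw+\tau^2\nabla v\cdot\nabla w\big)+\tau^2\big(\nabla_{\nabla v}X\cdot\nabla w+\nabla_{\nabla w}X\cdot\nabla v\big).
\end{align*}
Integrate the first term by parts. There is no boundary term, since $X\cdot\eta=0$. Hence
\[
\Big|\int g\,Xw\Big|\le C\int|\nabla X|\big(w+\tau^2|\nabla v||\nabla w|\big)\le C\|\nabla X\|_{L^2}\big(\tau^{1/4}+\tau^{1/8}\big).
\]
Taking the supremum over $g$ proves the third estimate.
\end{proof}

\subsection{Separation of components}

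\begin{proposition}\label{prop:sep}
For each $\beta>0$ there is $\eps>0$, independent of $j$, with the following property. Let $\lambda:\Sigma\to[0,1]$ be locally Lipschitz with bounded gradient. Suppose that $|\{0<\lambda<1\}|\le\eps$, and that
\begin{equation}\label{eq:small}
\int_\Sigma\xi^2|\nabla\lambda|^2\le\eps\int_\Sigma|\nabla\xi|^2
\end{equation}
for every compactly supported Lipschitz function $\xi$ vanishing on $\bd\Sigma$. Then some union $\Sigma'$ of components of $\Sigma\cap W'$ satisfies $\int_{\Sigma\cap W'}|\lambda-1_{\Sigma'}|\le\beta$.
\end{proposition}

\begin{proof}
\textbf{Step 1: approximation with small energy.} Choose $W'\Subset O_0\Subset W_0$ and $\varphi\in C_c^\infty(W_0;[0,1])$ with $\varphi=1$ on $O_0$. Let $u$ minimize
\[
\int_\Sigma\varphi^2\big(|\nabla u|^2+(u-\lambda)^2\big)
\]
over $W^{1,2}_{\rm loc}(\Sigma\cap\{\varphi>0\})$, and let $E_0\le C$ be the minimum. Then $0\le u\le 1$, $u$ is $C^2$ where $\varphi>0$, and
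\[
\Div(\varphi^2\nabla u)=\varphi^2(u-\lambda),\qquad\bd_\eta u=0 .
\]
In particular $\varphi^2|\Delta u|\le1+C\varphi|\nabla u|$. Lemma \ref{lem:hess} with $\zeta=(\varphi-s)_+^2$ shows that the vector fields $(\varphi-s)_+^2\nabla u$ are bounded in $W^{1,2}$, uniformly in $s>0$. They are tangent to $\bd\Sigma$. Applying Lemma \ref{lem:cutoff} with $Z=\spt\varphi$ and letting $s\to0$, we get
\[
\int\varphi^2|\nabla u\cdot\nabla\psi|\le C\tau^{1/8}.
\]
Test the equation for $u$ first with $u$ and then with $\lambda\psi$. This gives
\[
E_0=\int\varphi^2(\lambda-u)\lambda=\int\varphi^2(\lambda-u)\lambda(1-\psi)+\int\varphi^2\lambda\,\nabla u\cdot\nabla\psi+\int\varphi^2\psi\,\nabla u\cdot\nabla\lambda .
\]
By \eqref{eq:small} with $\xi=\varphi\psi$, the last term is at most $C\eps^{1/2}\tau^{-1}$. So $E_0\le C(\tau^{1/8}+\eps^{1/2}\tau^{-1})$. Taking $\tau=\eps^{1/4}$ shows that $E_0\to0$ as $\eps\to0$, uniformly in $j$.

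\textbf{Step 2: iteration.} Choose open sets $O_0\Supset O_1\Supset\dots\supset W'$, and cutoff functions $\zeta_k\in C_c^\infty(O_k)$ with $\zeta_k=1$ on $O_{k+1}$ and $|\nabla\zeta_k|\le C2^k$. Let $T(s)=\min\{1,(3s-1)_+\}$ and $u_0=T(u)$. Given $u_k:\Sigma\cap O_k\to[0,1]$, put
\[
Y_k=\int_{\Sigma\cap O_k}|\nabla u_k|^2+|\{0<u_k<1\}\cap O_k| .
\]
Chebyshev's inequality gives $Y_0\le\eps+18E_0$ and $|\{u_0\ne\lambda\}\cap O_0|\le\eps+9E_0$.

Let $v$ minimize $\int_{\Sigma\cap O_k}|\nabla v|^2+(v-u_k)^2$, and set $u_{k+1}=T(v)$. The minimum is at most $Y_k$. By Chebyshev's inequality, $u_{k+1}=u_k$ outside a set of area $10Y_k$, and the set $M=\{\frac16<v<\frac56\}$ has area at most $37Y_k$. Also $\Delta v=v-u_k$ and $\bd_\eta v=0$. Let $\theta$ be a fixed Lipschitz function that equals $1$ on $[\frac13,\frac23]$ and vanishes outside $(\frac16,\frac56)$. Lemma \ref{lem:hess} and \eqref{eq:sob} give
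\[
\|\zeta_k\nabla v\|_{L^{2\kappa}}^2+\|\zeta_k\theta(v)\|_{L^{2\kappa}}^2\le C4^kY_k .
\]
By H\"older's inequality on $M$,
\[
Y_{k+1}\le\int_M\zeta_k^2\big(9|\nabla v|^2+\theta(v)^2\big)\le C4^kY_k^{1+1/n}.
\]
If $Y_0$ is small, induction gives $Y_k\le4^{-nk}Y_0$. Then $u_k$ converges in $L^1(\Sigma\cap W')$ to a function with zero gradient and values in $\{0,1\}$. This function is $1_{\Sigma'}$ for a union of components $\Sigma'$, and its $L^1$ distance from $\lambda$ is at most $C(\eps+E_0)$.
\end{proof}

\subsection{The sheeting theorem}
The following statement contains Theorem \ref{thm:sheet}. It also describes the mass that accumulates on $\bd K$.

\begin{theorem}\label{thm:pieces}
Suppose that $K^\circ\cap W$ is simply connected, and that $(\Sigma_j)$ is locally stable in $W$ and converges to a varifold $V$.
\begin{itemize}
\item[(i)] If $S$ is a component of $\spt V\cap K^\circ$ of multiplicity $m$, then there are $m$ disjoint pieces, each converging to $S$ with multiplicity one in $W$.
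\item[(ii)] $V\llcorner\bd K$ is carried by the relative interiors of facets, where its multiplicity is locally constant. For each facet $F$ there is a piece converging to $V\llcorner F$.
\end{itemize}
Pieces belonging to different components or facets can be taken disjoint.
\end{theorem}

\begin{proof}
Let $\ell\ge0$ be concave and Lipschitz on $K_j$. It is an infimum of affine functions, so it is superharmonic on $\Sigma_j$. Testing with $\xi^2/(\ell+s)$ and letting $s\to0$ gives $\int\xi^2|\nabla\log\ell|^2\le4\int|\nabla\xi|^2$ for $\xi$ as in \eqref{eq:small}. For small $a>0$, let $\chi_a$ equal $0$ on $[0,a^2]$, equal $1$ on $[a,\infty)$, and be affine in the logarithm in between. Then
\begin{equation}\label{eq:hardy}
\int\xi^2|\nabla\chi_a(\ell)|^2\le\frac{4}{|\log a|^2}\int|\nabla\xi|^2 .
\end{equation}
If $\ell_j$ are such functions and converge uniformly, the finiteness of $\|V\|(\overline{W_0})$ gives
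\begin{equation}\label{eq:layer}
\lim_{a\to0}\limsup_{j\to\infty}|\Sigma_j\cap W_0\cap\{a^2\le\ell_j\le a\}|=0 .
\end{equation}

(i) By Schoen--Simon \cite{SS}, the limit is smooth and embedded in $K^\circ\cap W$, and the convergence is smooth there. The limit is two-sided since $K^\circ\cap W$ is simply connected. So over any compact part of $S$, the hypersurface $\Sigma_j$ consists of $m$ ordered graphs. Let $\delta_j=\dist(\cdot,\bd K_j)$, which is concave. For fixed $a$ and large $j$, define $\lambda$ on $\Sigma_j\cap W_0$ to be $\chi_a(\delta_j)$ on the $i$-th graph and $0$ elsewhere. By \eqref{eq:hardy} and \eqref{eq:layer}, Proposition \ref{prop:sep} applies if $a$ is small and $j$ is large. The hypersurface $\Sigma_j$ weighted by $\lambda$ tends to $S$ as $j\to\infty$ and then $a\to0$. A diagonal argument in $\beta$ and $W'$ gives the $i$-th piece.

(ii) In the same way, $\lambda=1-\chi_a(\delta_j)$ gives a piece $\Sigma_j^0$ converging to $V_0=V\llcorner\bd K$. Let $x_0\in\spt V_0$ be a point where $K$ has a unique unit outer normal $e$. In a small ball $B$ about $x_0$, all unit outer normals of $K$ and of $K_j$, $j$ large, are within $\frac1{10}$ of $e$. Let $G(\nu)$ be smooth, with $G=0$ for $|\nu\cdot e|\le\frac14$ and $G=1$ for $|\nu\cdot e|\ge\frac12$. Then $G=0$ on $\bd\Sigma^0_j\cap B$.

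Since $V_0$ is rectifiable, its tangent planes are those of $\bd K$. So the area of $\Sigma_j^0\cap\{|\nu\cdot e|\le\frac12\}$ tends to zero locally in $B$. As $\int|A|^2$ is bounded, $\int|\nabla G|\to0$ locally in $B$. Passing to the limit in $\int_{\Sigma^0_j}\Div(GX)=0$ shows that $V_0$ is stationary in $B$ for all vector fields $X$. By the maximum principle of Solomon and White \cite{SW}, $\spt V_0$ contains a neighborhood of $x_0$ in the supporting hyperplane. Thus $x_0$ lies in the relative interior of a facet. This applies to $\|V_0\|$-a.e.\ point, because $\mH^n(\bd^EK)=0$.

Let $F$ be a facet with outer normal $e$. Put $\ell_j(x)=\max_{y\in K_j}y\cdot e-x\cdot e$. Then $\lambda=1-\chi_a(\ell_j)$ gives a piece converging to $V\llcorner F$. Near the relative interior of $F$ its co-normals tend to $e$. So $V\llcorner F$ is stationary there for vector fields parallel to $F$, and the constancy theorem applies.

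Finally, any two of our pieces overlap in a union of components whose area tends to zero locally. These components can be discarded.
\end{proof}

\section{The free boundary condition in the limit}\label{sec:bdry}

The goal of this section is to verify Definition \ref{def:fbmh} for limits. Let $(\Sigma_j)$ be locally stable in $W$. Let $\sigma_j$ be the image of $\mH^{n-1}\llcorner\bd\Sigma_j$ under $x\mapsto(x,\nu,\eta)$. By \eqref{eq:trace}, after passing to a subsequence, $\sigma_j\to\sigma$ as Radon measures on $W\times\mS^n\times\mS^n$. On $\spt\sigma$ we have $\eta\in N_K(x)$ and $\eta\perp\nu$. Put $q=\frac{2n-2}{2n-3}>1$.

\begin{lemma}\label{lem:proj}
Let $G\in C_c^1(W\times\mS^n)$, let $\Phi:\R^{n+1}\to\R^{n-1}$ be $C^2$, and let $J$ be the Jacobian of $\Phi|_{\Sigma_j}$.
\begin{itemize}
\item[(i)] The measures $\Phi_\#(GJ^2\,\mH^n\llcorner\Sigma_j)$ have densities bounded in $BV(\R^{n-1})$.
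\item[(ii)] The measures $\Phi_\#(G\det(\nu,\eta,D\Phi)\,\sigma_j)$ have densities bounded in $L^q(\R^{n-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(c_{ab})$ be the cofactor matrix of $(\nabla\Phi_a\cdot\nabla\Phi_b)$. For a $C^1$ vector field $Y$ on $\R^{n-1}$, put $X=G\sum c_{ab}Y_a(\Phi)\nabla\Phi_b$. Then
\[
|\Div X-GJ^2(\Div Y)(\Phi)|\le C(1+|A|)\sup|Y| .
\]
The divergence theorem gives (i).

For smooth $g$ on $\R^{n-1}$, apply Stokes' theorem to $G\,\Phi^*(g\,dy)$. With a cutoff function $G_1\ge0$ equal to $1$ on $\spt G$, we get
\[
\Big|\int G\,g(\Phi)\det(\nu,\eta,D\Phi)\,d\sigma_j\Big|\le\int_{\Sigma_j}|\nabla G||g(\Phi)|J\le C\Big(\int_{\Sigma_j}G_1\,g(\Phi)^2J^2\Big)^{1/2}.
\]
By (i) and the Sobolev embedding of $BV$, the right side is at most $C\|g\|_{L^{2n-2}}$. This proves (ii).
\end{proof}

\begin{lemma}\label{lem:plane}
If $\mH^{n-1}(Z)=0$, then $\sigma\{x\in Z\}=0$. Moreover, $N_K(x)\subset\Span(\nu,\eta)$ for $\sigma$-a.e.\ $(x,\nu,\eta)$.
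\end{lemma}

\begin{proof}
Let $\bar\eta(x,\nu)$ be the conditional mean of $\eta$ given $(x,\nu)$. It is orthogonal to $\nu$, and it is non-zero by \eqref{eq:star}. Let $Y\subset\R^{n-1}$ be a Lebesgue null set. Since $G$ is arbitrary in Lemma \ref{lem:proj}(ii),
\[
\det(\nu,\bar\eta,D\Phi)=0\qquad\sigma\text{-a.e.\ on }\{\Phi(x)\in Y\}.
\]
Let $\Phi$ run through the coordinate projections, with $Y=\Phi(Z)$. These determinants cannot all vanish, so $\sigma\{x\in Z\}=0$.

The second claim is trivial off $\bd^EK$. Let $M=\{h_1=h_2=0\}$ be a local chart of one of the $C^2$ submanifolds covering $\bd^EK$. Take for $\Phi$ the function $h_i$ together with any $n-2$ coordinates, and take $Y=\{y_1=0\}$. We find that $(T_xM)^\perp=\Span(\nu,\bar\eta)$ for $\sigma$-a.e.\ triple with $x\in M$. At a density point $x$ of $M\cap K$ in $M$, the space $T_xM$ lies in the tangent cone of $K$, so $N_K(x)\subset(T_xM)^\perp$. By the first claim the remaining points are negligible. Since $\eta\in N_K(x)$, the plane $\Span(\nu,\bar\eta)$ equals $\Span(\nu,\eta)$.
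\end{proof}

We will twice use the following localization. Let $(x_0,\nu_0,\eta_0)\in\spt\sigma$ satisfy $N_K(x_0)\subset\Pi:=\Span(\nu_0,\eta_0)$, and let $\pi$ be the orthogonal projection onto $\Pi^\perp$. By \eqref{eq:star}, $\eta_0$ is the only unit vector in $N_K(x_0)$ orthogonal to $\nu_0$. Let $0\le G\le1$ equal $1$ near $(x_0,\nu_0)$. If its support is small and $j$ is large, then $\eta$ is as close to $\eta_0$ as we wish on $\bd\Sigma_j\cap\spt G$. There $\det(\nu,\eta,D\pi)$ has a fixed sign and modulus at least $\frac12$. Lemma \ref{lem:proj}(ii) shows that
\begin{equation}\label{eq:equi}
\pi_\#(G\sigma_j)\ \text{ is bounded in }L^q(\Pi^\perp).
\end{equation}

\begin{lemma}\label{lem:extreme}
If the $K_j$ are Gaussian smoothings of $K$, then $\eta$ is an extreme normal $\sigma$-almost everywhere.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:plane} and Lusin's theorem, there is a compact set of triples of positive measure on which $N_K(x)$ is a two-dimensional sector in $\Span(\nu,\eta)$, depends continuously on $x$, and has $\eta$ in its relative interior. Take $(x_0,\nu_0,\eta_0)$ in the support of the restriction of $\sigma$ to this set, and localize as above. Let $Z$ be the set of base points of those triples that lie in $\spt G$. Then $\int_{\{x\in Z\}}G\,d\sigma>0$.

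For $y\in\pi(Z)$, let $\mu_j(y)$ be the infimum of $\II(\nu,\nu)$ over $\bd\Sigma_j\cap\spt G\cap\pi^{-1}(y)$. We claim that $\mu_j(y)\to\infty$, provided $\spt G$ is small.

Write $y=\pi(z)$ with $z\in Z$. The subdifferential of $\gamma$ at $z$ is a segment $[a,b]$, and $a,b$ span the extreme rays of $N_K(z)$. The functions $x\mapsto(\gamma_{s_j}(z+s_jx)-1)/s_j$ converge locally smoothly to the convolution of $\max\{a\cdot x,b\cdot x\}$ with the unit Gaussian. This limit has the form
\[
f(x)=\tfrac12(a+b)\cdot x+h((a-b)\cdot x),\qquad h''>0,\quad h'(\R)=(-\tfrac12,\tfrac12).
\]
The normals of the convex curve $\{f=0\}\cap\Pi$ sweep out the open sector between the projections of $a$ and $b$ to $\Pi$. By continuity of $N_K$ on $Z$, this sector contains a fixed neighborhood of $\eta_0$, and $(a-b)\cdot\nu\ne0$ for $\nu$ in a fixed neighborhood of $\nu_0$. Normals close to $\eta_0$ are therefore attained on a compact arc of the curve. The normal of a convex curve turns monotonically. Hence the points of $\bd K_j\cap(z+\Pi)$ with normal close to $\eta_0$ lie within $O(s_j)$ of $z$. At these points $\II(\nu,\nu)\ge c(z)/s_j$, because $h''>0$. The claim follows.

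By \eqref{eq:stab}, $\int G\,\II(\nu,\nu)\,d\sigma_j\le C$. Together with \eqref{eq:equi}, this gives for each $L>0$
\[
\pi_\#(G\sigma_j)(\pi(Z))\le C/L+C\,\mH^{n-1}(\{\mu_j\le L\})^{1-1/q}.
\]
So the left side tends to zero. The densities converge weakly in $L^q$, so $\pi_\#(G\sigma)(\pi(Z))=0$. This is a contradiction.
\end{proof}

We now pass from stability to bounded index. For use in Section \ref{sec:minmax}, we allow a perturbation of the metric.

\begin{proposition}\label{prop:limit}
Let $B\subset K^\circ$ be a closed ball, possibly empty. Let $g_j$ be metrics that are Euclidean outside $B$ and converge smoothly to the Euclidean metric. Let $\Sigma_j$ be compact classical FBMHs in $(K_j,g_j)$ with bounded area and index. Then a subsequence converges to a varifold $V$ and is locally stable in $W=\R^{n+1}\setminus(B\cup\cS)$ for a finite set $\cS\subset K$. Each component $\Sigma$ of $\spt V\cap K^\circ$ is stationary with free boundary. It is an FBMH if the $K_j$ are Gaussian smoothings.
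\end{proposition}

\begin{proof}
A hypersurface of index at most $I$ cannot be unstable in $I+1$ disjoint open sets. This gives $\cS$ in the usual way. By Sharp's compactness theorem \cite{Sh}, whose proof is local, $\spt V\cap K^\circ$ is a smooth embedded minimal hypersurface, also across $\cS$.

By the convex hull property, every component of $\Sigma\cap W$ reaches $\bd K$. By the interior monotonicity formula there are finitely many. Theorem \ref{thm:pieces} thus gives a piece converging to $\Sigma$ with multiplicity one in $W$, which we orient like $\Sigma$. Let $\sigma$ be its limit boundary measure. It is finite by \eqref{eq:trace}.

For $G$ compactly supported in $W\times\mS^n$, identity \eqref{eq:weak} holds on the piece by the divergence theorem. It passes to the limit, because the convergence is smooth in $K^\circ\cap W$, the area of the piece near $\bd K$ is small, and $\nabla G$ is bounded in $L^2$. The identity also holds for $G$ vanishing near $\bd K$.

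It remains to treat a point $x_0\in\cS\cap\bd K$. Let $\zeta_k$ be standard cutoff functions of the dyadic annuli of radius $r=2^{-k}$ about $x_0$. If $\int_\Sigma|A|^2\zeta_k^2>\int|D\zeta_k|^2d\|V\|$, then $Q(\zeta_k)<0$ on $\Sigma_j$ for large $j$. By the index bound, this happens for only finitely many $k$. For the others, Lemma \ref{lem:growth} gives
\[
\int_\Sigma|A|\zeta_k\le Cr^{-1}\|V\|(B_{4r}(x_0))\le Cr^{1/2}.
\]
Hence $|A|\in L^1(\Sigma)$. Since $\|V\|(B_r(x_0))=o(r)$, a cutoff at $x_0$ extends \eqref{eq:weak} to all $G$. The last assertion is Lemma \ref{lem:extreme}.
\end{proof}

\section{Convergence of free boundary minimal hypersurfaces with bounded index}\label{sec:compact}

In this section we prove Theorem \ref{thm:compact}. If the limit has two sheets, we minimize area between them and obtain a flat hypersurface. The first lemma shows that the sheets must then be flat as well.

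Let $\cS$ be finite and $W=\R^{n+1}\setminus\cS$. By a \emph{leaf} we mean either the relative interior of a facet, or a connected, smooth, properly embedded minimal hypersurface of $K^\circ$ with finite area, whose area in $B_r(x)$ is $o(r)$ for each $x\in\cS$.

\begin{lemma}\label{lem:frankel}
Let $(\Gamma_j)$ and $(\Sigma_j)$ be locally stable in $W$, with $\Gamma_j\cap\Sigma_j=\emptyset$. Suppose they converge to positive multiples of leaves $P$ and $S$, and that $P$ is flat. Then $\overline P$ and $\overline S$ are parallel flat cross-sections.
\end{lemma}

\begin{proof}
Let $\sigma$ be the limit boundary measure of $(\Sigma_j)$ and $m$ the multiplicity of $S$. Then
\begin{equation}\label{eq:fv}
m\int_S\Div_SX=\int X\cdot\eta\,d\sigma
\end{equation}
for $X$ supported in $W$. Cutting off $X=x$ at $\cS$ shows that $\sigma$ is finite, and then \eqref{eq:fv} extends to all $X$. The same holds for $P$. It follows that the co-normal of a flat leaf lies in $N_K(x)$ at almost every point of its relative boundary. So the closure of a flat leaf is a flat cross-section.

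We may assume that $S\ne P$. If $S$ lies in $\bd K$ and $P$ does not, we exchange their roles. Let $t$ be an affine function with unit gradient $e$ that vanishes on $P$. We can choose its sign so that $t>0$ on $S$. This is clear if $P\subset\bd K$. Otherwise it follows from smooth convergence, disjointness and the maximum principle.

Since $K\subset\overline P+\R e$, outer normals at points with $t>0$ satisfy $\eta\cdot e\ge0$. We will show that
\begin{equation}\label{eq:noflux}
\sigma\{t=0,\ \eta\cdot e<0\}=0 .
\end{equation}
Then \eqref{eq:fv} with $X=e$ gives $\eta\cdot e=0$ almost everywhere. With $X=te$ it gives $\int_S|\nabla t|^2=0$, and the lemma follows.

Suppose that \eqref{eq:noflux} fails. By Lemma \ref{lem:plane}, the set in \eqref{eq:noflux} contains a triple $(x_0,\nu_0,\eta_0)\in\spt\sigma$ with $N_K(x_0)\subset\Pi=\Span(\nu_0,\eta_0)$, such that one of two cases holds. Either $x_0\in P$, and then $\eta_0=-e$. Or $x_0$ is a relative boundary point at which $P$ has a unique co-normal $\eta_P$. In that case $\eta_P\in N_K(x_0)\subset\Span(e,\eta_P)$, so $\Pi=\Span(e,\eta_P)$. In both cases $e\in\Pi$, and $x_0+\Pi$ meets $P$ and $K^\circ$.

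Localize with $G$ and $\pi$ as in \eqref{eq:equi}, and slice by the planes $\pi^{-1}(y)$, $y\in\pi(\spt G)$. If $\spt G$ is small, each plane meets $P$ and contains a point of $K$ at a definite distance from $\bd K$. We discard the $y$ in a small neighborhood of $\pi(\cS)$. For almost every remaining $y$, the slices of $\Sigma_j$ and $\Gamma_j$ are compact curves with endpoints on $\bd K_j$.

\emph{Slices of $\Sigma_j$.} By \eqref{eq:equi}, for $y$ in a set of measure at least $c$, the slice has an endpoint where $G=1$. There $\eta\cdot e\le-c$. At the other end of the same arc, $\det(\nu,\eta,D\pi)$ has the opposite sign, so $G=0$. By the coarea formula, the set of $y$ for which this arc stays in $\{t<\tau\}$ has measure at most
\[
\int_{\Sigma_j\cap\{t<\tau\}}|\nabla G|\le C\Area(S\cap\{t\le\tau\})^{1/2}+o(1).
\]
Fix $\tau>0$ small. Then for $y$ in a set of measure at least $c/2$, the slice of $\Sigma_j$ joins a boundary point with $\eta\cdot e\le-c$ to a point with $t\ge\tau$.

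\emph{Slices of $\Gamma_j$.} Let $0<\eps<\tau$. Let $H(x,\nu)$ be smooth, equal to $1$ if $|t|+\dist(\nu,\pm e)\le\eps/2$, and equal to $0$ if this quantity is at least $\eps$. Apply Lemma \ref{lem:proj}(i) to $\Gamma_j$ with a test function supported in $\{H=1\}$. By compactness in $BV$, the densities converge in $L^1$. So for $y$ outside a set of measure $o(1)$, the slice contains a point where $H=1$. Also $\int_{\Gamma_j}|\nabla H|\to0$ locally, since $\nabla H$ is bounded in $L^2$ and is supported on a set of vanishing area. Thus for $y$ outside a set of measure $o(1)$, the slice has a component on which $H>0$.

This component is nearly orthogonal to $e$. It is therefore an arc that crosses the planar convex domain $K_j\cap\pi^{-1}(y)$ inside $\{|t|<\eps\}$. At its two ends, the unit normals of this domain are nearly opposite and have $e$-component $O(\eps)$. The ends divide the boundary of the domain into a lower and an upper arc. If $\eps$ is small, monotonicity of the normal shows that every point with $\eta\cdot e\le-c$ lies on the lower arc, and that $t<\eps$ on the lower arc. Hence the slice of $\Gamma_j$ separates such points from $\{t\ge\tau\}$.

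For large $j$, some $y$ has both properties. Then $\Sigma_j$ meets $\Gamma_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Apply Proposition \ref{prop:limit} with $B=\emptyset$. By \eqref{eq:lower}, Lemma \ref{lem:growth} and Theorem \ref{thm:pieces}, $V$ is a non-zero sum of leaves with integer multiplicities. If $V$ is one interior leaf of multiplicity one, then (i) holds by Proposition \ref{prop:limit} and Allard's regularity theorem. If $V$ is a multiple of one facet, then (ii) holds by \eqref{eq:fv}.

Otherwise, let $S^1,S^2$ be any two distinct leaves of $V$, or twice the same interior leaf if its multiplicity is at least two. We show that their closures are parallel flat cross-sections. This gives (ii), since parallel flat cross-sections have equal area.

Fix points $p^i\in S^i\setminus\cS$. For small $\rho>0$, let $T_\rho$ be the union of the balls $\overline{B_\rho(x)}$ for $x\in\cS\cap K^\circ$, and of the sets $\{sy:s\ge1,\ |y-x|\le\rho\}$ for $x\in\cS\cap\bd K$. Then $U_j=K_j^\circ\setminus T_\rho$ is a star-shaped domain with finitely many disjoint balls removed, so it is simply connected. Let $\rho=\rho_j\to0$ slowly.

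By Theorem \ref{thm:pieces}, there are distinct components $\Sigma_j^1,\Sigma_j^2$ of $\Sigma_j\setminus T_\rho$ that lie in pieces for $S^1,S^2$ and contain points tending to $p^1,p^2$. By \eqref{eq:lower} and the constancy theorem, a subsequence of $\Sigma_j^i$ converges to a positive multiple of $S^i$. Each $\Sigma_j^i$ separates $U_j$. Let $\Omega^i$ be the side that does not contain the other component.

Minimize the relative perimeter in $U_j$ among sets $E$ with $\Omega^1\subset E\subset U_j\setminus\Omega^2$. A classical FBMH minimizes relative area in a small neighborhood of each of its points. By submodularity of the perimeter, the minimizer $E$ is therefore an unconstrained local minimizer. By Gr\"uter \cite{Gr}, its relative boundary $\Gamma_j$ is a classical FBMH in $K_j\setminus T_\rho$. By the maximum principle and the Hopf lemma, each component of $\Gamma_j$ either equals some $\Sigma_j^i$ or is disjoint from both. In either case it minimizes at least on one side, so $\Gamma_j$ is stable.

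Comparing $E$ with $\Omega^1$ and with $(E\setminus B_r(x))\cup\Omega^1$ gives
\[
\Area(\Gamma_j)\le C,\qquad\Area(\Gamma_j\cap B_r(x))\le\Area(\Sigma_j\cap B_{r}(x))+Cr^n .
\]
Hence there are functions $\zeta$, vanishing near $\cS$ and equal to $1$ outside an arbitrarily small neighborhood of $\cS$, for which $\limsup_j\int_{\Gamma_j}|\nabla\zeta|^2$ is arbitrarily small. For $n\ge3$, use a linear cutoff and Lemma \ref{lem:growth}. For $n=2$, use a logarithmic cutoff and Lemma \ref{lem:quad}. By stability, $\int_{\Gamma_j}|A|^2\to0$ locally in $W$.

Since $\Gamma_j$ separates $\Omega^1$ from $\Omega^2$, it comes arbitrarily close to any fixed path from $p^1$ to $p^2$ in $K\setminus\cS$. By \eqref{eq:lower}, its limit is non-zero. Theorem \ref{thm:pieces} gives a piece of $(\Gamma_j)$ that converges to a positive multiple of a flat leaf.

Pass to a subsequence. If $\Gamma_j$ is disjoint from both $\Sigma_j^i$, apply Lemma \ref{lem:frankel} to this piece and each $\Sigma_j^i$. If instead, say, $\Sigma_j^1\subset\Gamma_j$, then $S^1$ is flat, and we apply the lemma to $\Sigma_j^1$ and $\Sigma_j^2$.
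\end{proof}

In $\R^3$ the limits can be parametrized in the classical way.

\begin{proposition}\label{prop:param}
Let $n=2$, and let $\Sigma$ be as in Theorem \ref{thm:compact}(i). There are a compact bordered Riemann surface $M$ and a continuous map $f:M\to K$ such that $f(\bd M)\subset\bd K$ and $f$ maps the interior of $M$ conformally and diffeomorphically onto $\Sigma$.
\end{proposition}

\begin{proof}
Cycles in $\Sigma$ lift to $\Sigma_j$. If a lift bounds in $\Sigma_j$, it bounds inside its convex hull, so the cycle bounds in $\Sigma$. By \eqref{eq:betti}, $\Sigma$ has finite topology. It is therefore conformal to the interior of a compact bordered surface $M$, possibly with punctures. At a puncture, the bounded harmonic map $f$ would extend with a value in $\bd K$. The maximum principle excludes this.

By the Courant--Lebesgue lemma, each point of $\bd M$ has half-disk neighborhoods $\Delta$ such that $f(\Delta)$ has arbitrarily small area and the image of the bounding half-circle is arbitrarily short. Suppose the diameters of these $f(\Delta)$ stay bounded below. Then, for a fixed $s>0$, each contains a point $y$ at distance more than $s$ from that curve and from $\cS$. The component of $\Sigma\cap B_s(y)$ through $y$ lies in $f(\Delta)$. By Theorem \ref{thm:pieces} in $B_s(y)$ and \eqref{eq:lower}, its area is at least $cs^2$, a contradiction. So $f$ extends continuously, and $f(\bd M)\subset\bd K$ by properness.
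\end{proof}

\section{Existence of infinitely many free boundary minimal hypersurfaces}\label{sec:minmax}

In this section the $K_j$ are Gaussian smoothings of $K$. The mod $2$ relative $n$-cycles of $K_j$ are the relative boundaries of sets of finite perimeter, and a set is determined by its boundary up to complement. Let $\alpha$ be the mod $2$ cohomology class of this double cover. A \emph{$p$-sweepout} is a flat-continuous family of cycles over a finite complex, without concentration of mass, on which $\alpha^p\ne0$. The width $\omega_p(K_j,g)$ is the infimum of the largest mass in a $p$-sweepout. We use three known facts.

\begin{itemize}
\item[(a)] Euclidean widths are monotone under inclusion, scale like area, and satisfy $\omega_p\le Cp^{1/(n+1)}$ \cite{Gu,LMN}. In particular $\omega_p(K_j)\to\omega_p(K)$.
\item[(b)] For a smooth metric $g$ on $K_j$ with strictly convex boundary, $\omega_p(K_j,g)=\sum m_i\Area(\Sigma_i)$. Here the $m_i$ are positive integers, and the $\Sigma_i$ are disjoint, compact, connected classical FBMHs of total index at most $p$ \cite{GLWZ}.
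\item[(c)] In the Euclidean metric, any two compact classical FBMHs of $K_j$ intersect \cite[Lemma 2.4]{FL}, and none is stable. By \cite[Theorem 1.1]{SWZ} and the compactness theorem of \cite{ACS1}, one can then take a single hypersurface of multiplicity one in (b).
\end{itemize}

Let $B'\Subset B\subset K^\circ$ be balls, with $B$ closed. Let $0\le\varphi\le1$ be smooth, supported in $B$, and equal to $1$ on $B'$. For $0\le s\le\frac12$, let $g_s$ be $(1-s\varphi)^{2/n}$ times the Euclidean metric. The next lemma is a form of the Lusternik--Schnirelmann inequality of Gromov and Guth \cite{Gu}.

\begin{lemma}\label{lem:LS}
There is $c=c(B')>0$ such that $\omega_p(K_j,g_s)\le\omega_{p+1}(K_j)-cs$.
\end{lemma}

\begin{proof}
Let $\{\bd U_z\}_{z\in X}$ be a $(p+1)$-sweepout. The function
$v(z)=\min\{|B'\cap U_z|,|B'\setminus U_z|\}/|B'|$
is continuous. After subdivision, $X$ is the union of subcomplexes $X_1\subset\{v>\frac14\}$ and $X_2\subset\{v<\frac12\}$. On $X_2$ we can choose $U_z$ continuously, so $\alpha$ vanishes there. Since $\alpha^{p+1}\ne0$ on $X$, the family over $X_1$ is a $p$-sweepout. By the relative isoperimetric inequality, each of its cycles has mass at least $c$ in $B'$. Passing to $g_s$ lowers the mass of each by at least $cs$.
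\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement about $\omega_p(K)$ follows from (a), (c) and Theorem \ref{thm:compact}.

Let $\mathcal M$ be the set of FBMHs of $K$ that arise from Proposition \ref{prop:limit}, and suppose it is finite. Only finitely many facets are flat cross-sections, because the areas of flat cross-sections are bounded below. Let $\mathcal A$ be the set of positive integer multiples of the areas of these facets and of the elements of $\mathcal M$. Then
\begin{equation}\label{eq:count}
\#(\mathcal A\cap[0,L])\le CL\qquad\text{for all }L>0.
\end{equation}
Choose $B\subset K^\circ$ disjoint from all elements of $\mathcal M$, and fix $p$.

There is $s_0>0$ such that, for $s\le s_0$ and large $j$, the hypersurfaces given by (b) for $(K_j,g_s)$ avoid $B$. Otherwise Proposition \ref{prop:limit}, applied along a sequence with $s\to0$ and $j\to\infty$, would give an element of $\mathcal M$ that meets $B$. These hypersurfaces are therefore Euclidean classical FBMHs of index at most $p$. By (c), there is only one for each $j$ and $s$, and by \eqref{eq:lower} its multiplicity is bounded.

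The functions $s\mapsto\omega_p(K_j,g_s)$ are uniformly Lipschitz, so a subsequence converges to a continuous function $w$. By Theorem \ref{thm:compact}, $w(s)\in\mathcal A$ for $s\le s_0$. Hence $w$ is constant on $[0,s_0]$, and Lemma \ref{lem:LS} gives
\[
\omega_p(K)=w(0)=w(s_0)\le\omega_{p+1}(K)-cs_0 .
\]
Thus the widths form a strictly increasing sequence in $\mathcal A$. By \eqref{eq:count} and (a), $p\le C\omega_p(K)\le Cp^{1/(n+1)}$ for all $p$, which is false.
\end{proof}

\begin{remark}
Where $\bd K$ is smooth, the Gaussian smoothings converge smoothly. By the curvature estimates of \cite{GLZ}, each element of $\mathcal M$ is then smooth up to that part of the boundary and meets it orthogonally, outside its finite set $\cS$.
\end{remark}

\appendix

\section{Area growth at the boundary}\label{app}

In a convex domain the boundary term in the monotonicity formula has the unfavorable sign. The next two lemmas are the substitutes used above.

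\begin{lemma}\label{lem:growth}
Let $V$ be the limit varifold in Proposition \ref{prop:limit}, and let $x_0\in K$. Then $\|V\|(B_r(x_0))\le C(x_0)\,r^{n-1/2}$ for small $r$.
\end{lemma}

\begin{proof}
At interior points this follows from the monotonicity formula. Let $x_0\in\bd K$. Near $x_0$ we have $\delta V(X)=\int X\cdot\eta\,d\sigma$ with $\eta\in N_K(x)$, and \eqref{eq:trace} passes to the limit for ambient functions.

As $x\to x_0$ in $\bd K$, limits of unit normals $\eta\in N_K(x)$ lie in $N_K(x_0)$, and limits of $(x-x_0)/|x-x_0|$ lie in the tangent cone. Hence $(x-x_0)\cdot\eta\le\eps(r)r$ in $B_r(x_0)$, where $\eps(r)\to0$.

Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put $\chi_r=\chi(|x-x_0|/r)$ and $m(r)=\int\chi_r\,d\|V\|$. Taking $X=\chi_r\,(x-x_0)$ gives
\[
nm-rm'\le\eps(r)\,r\int\chi_r\,d\sigma\le C\eps(r)(rm+rm').
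\]
So $rm'\ge(n-\frac12)m$ for small $r$. Integrating proves the lemma.
\end{proof}

\begin{lemma}\label{lem:quad}
Let $n=2$, and let $\Sigma=\Sigma_j$ be as in Theorem \ref{thm:compact}. Then $\Area(\Sigma\cap B_r(x))\le Cr^2$ for all $x$ and $r$.
\end{lemma}

\begin{proof}
\textbf{Step 1: total curvature.} The surface is connected by \cite[Lemma 2.4]{FL}. If its index is at most $I$, then by \cite{ACS2,Sa},
\begin{equation}\label{eq:betti}
b_1(\Sigma)\le3I .
\end{equation}
So the double of $\Sigma$ has genus at most $3I$. Splitting functions into even and odd parts shows that $\int|\nabla f|^2-|A|^2f^2$ has index at most $2I$ on the double. Korevaar \cite{Ko} proved that $\lambda_k\cdot\Area\le C(\mathrm{genus}+1)k$ on closed orientable surfaces. Applying this with $k=2I$ to smooth positive approximations of the conformal factor $|A|^2$ gives $\int_\Sigma|A|^2\le C$.

\textbf{Step 2: intrinsic balls.} Let $d$ be the intrinsic distance and $p$ an interior point. Since $\bd\Sigma$ is strictly convex, shortest paths from $p$ are geodesics. In polar coordinates the area element is $J\,ds\,d\theta$ for $s<c(\theta)$, where $c(\theta)$ is the cut distance, and
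\[
J''=\tfrac12|A|^2J,\qquad J(0)=0,\qquad J'(0)=1 .
\]
Thus $J'$ is non-decreasing and $J\le sJ'$. By Step 1, $\Area D(p,s)\le Cs^2$.

\textbf{Step 3: a chord-arc estimate.} Suppose that $\ell=d(p,p')\le1$ and $|p-p'|\le\ell/2$. We claim that
\begin{equation}\label{eq:chord}
\int_{\{\ell/16<d(p,\cdot)<2\ell\}}|A|^2\ge c .
\end{equation}
Consider a shortest geodesic from $p$ to a point of $D(p',\ell/16)$, with direction $\theta$. Its part with $s\ge\ell/8$ has length at least $13\ell/16$, and the endpoints of this part are at most $11\ell/16$ apart in $\R^3$. So its tangent turns by a definite angle, and $\int|A|^2ds\ge c/\ell$ along it. Put
\[
k(\theta)=\int_{\ell/16}^{\min\{c(\theta),2\ell\}}|A|^2J\,ds .
\]
Since $J\ge J'(\ell/16)\,\ell/16$ for $s\ge\ell/8$, we have $k(\theta)\ge cJ'(\ell/16)$. Hence $J\le2\ell(J'(\ell/16)+k(\theta))\le C\ell k(\theta)$ along the geodesic. Integrating over these directions gives $\Area D(p',\ell/16)\le C\ell^2\int k\,d\theta$. Now \eqref{eq:chord} follows from \eqref{eq:lower}.

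\textbf{Step 4: counting.} Let $\mathcal P$ be a maximal set of interior points of $\Sigma\cap B_r(x)$ with mutual intrinsic distances at least $4r$. By Step 2 it suffices to bound $\#\mathcal P$. By \eqref{eq:lower} and the area bound, $\Sigma$ is covered by boundedly many sets of intrinsic diameter at most $1$. So we may assume that $\mathcal P$ has diameter at most $1$.

Call an integer $i$ \emph{active} for $p\in\mathcal P$ if $2^{-i-1}<d(p,p')\le2^{-i}$ for some $p'\in\mathcal P$. By \eqref{eq:chord} and Step 1, each point has at most $L$ active integers, where $L$ is independent of $j$, $x$ and $r$.

By Step 2 and \eqref{eq:lower}, a subset of diameter $\ell\in(0,1]$ is a union of at most $N$ subsets of diameter at most $\ell/8$, with $N$ uniform. Each point of the original subset is at distance at least $\ell/2$ from another of its points. So it has at least one fewer active integer within its smaller subset. By induction, $\#\mathcal P\le N^L$.
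\end{proof}

\end{document}
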